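# The first correction to the semi-flat metric on the moduli space of Higgs bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Mochizuki, the Hitchin metric approaches the semi-flat metric exponentially fast along every ray $(E,t\theta)$ with smooth spectral curve. In every rank, and for arbitrary ramification, we prove that the difference is $O(t^{-1/2}e^{-2Mt})$, where $M$ is defined by webs on the spectral curve. We also expand the difference in Bessel functions, with a remainder of almost twice this exponent. In rank two, $M$ is the length of a shortest saddle connection, and we compute the coefficients. This proves the rate and the first correction predicted by Gaiotto, Moore and Neitzke in rank two. The bound is optimal on every smooth Hitchin fibre in rank two, and on a non-empty open set of fibres in each higher rank.

MSC: 53C07, 53C26, 14D21.
Keywords: Higgs bundle, Hitchin metric, semi-flat metric, saddle connection, web.

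## 1 Introduction

### 1.1 Two metrics on the moduli space

#### 1.1.1 Hitchin metric

Fix a compact Riemann surface $X$ of genus at least $2$ and an integer $n\ge2$. We write $\mathcal M$ for the moduli space of stable Higgs bundles of rank $n$ and degree $0$. Every $(E,\theta)\in\mathcal M$ has a harmonic metric $h$, that is, a solution of $R(h)+[\theta,\theta_h^\dagger]=0$ [Hi, Si].

A tangent vector is represented by a unique $\operatorname{End}(E)$-valued $1$-form $u$ which is harmonic:
$$(\bar\partial+\operatorname{ad}\theta)u=(\partial_h+\operatorname{ad}\theta_h^\dagger)u=0.$$
The Hitchin metric and the holomorphic symplectic form are
$$g_H(u,v)=2\sqrt{-1}\int_X\operatorname{tr}\bigl(u^{1,0}\wedge(v^{1,0})^\dagger-u^{0,1}\wedge(v^{0,1})^\dagger\bigr),\qquad \Omega(u,v)=-\int_X\operatorname{tr}(u\wedge v).$$
The metric $g_H$ is hyperkähler.

#### 1.1.2 Semi-flat metric

Let $\Phi:\mathcal M'\to\mathcal A'$ be the part of the Hitchin fibration on which the spectral curves $\pi:\Sigma_b\to X$ are smooth. Let $\lambda$ be the Liouville form on $\Sigma_b\subset T^*X$. Put
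$$\Gamma_b=H_1(\Sigma_b,\mathbb Z),\qquad T_b=\operatorname{Hom}(\Gamma_b,U(1)),\qquad Z_\gamma(b)=\int_\gamma\lambda,\qquad e_\gamma(\chi)=\chi(\gamma).$$

Let $\mathcal L_\chi$ be the flat line bundle with holonomy $\chi\in T_b$. After choosing $K_X^{1/2}$, we identify $T_b$ with $\Phi^{-1}(b)$ by the spectral correspondence [BNR]:
$$\chi\longmapsto E_\chi=\pi_*\bigl(\pi^*K_X^{(n-1)/2}\otimes\mathcal L_\chi\bigr).$$
The points $\chi=1$ form a Hitchin section.

Varying $b$ with $\chi$ fixed defines the horizontal tangent space $\mathcal H\simeq H^{1,0}(\Sigma_b)$. The vertical tangent space is $\mathcal V\simeq H^{0,1}(\Sigma_b)$. The semi-flat metric $g_{\rm sf}$ is Kähler and makes $\mathcal H$ and $\mathcal V$ orthogonal. For $\nu\in\mathcal H$ and $\tau\in\mathcal V$,
$$g_{\rm sf}(\nu,\nu)=2\sqrt{-1}\int\nu\wedge\bar\nu,\qquad g_{\rm sf}(\tau,\tau)=-2\sqrt{-1}\int\tau\wedge\bar\tau,\qquad \Omega(\tau,\nu)=-\int\tau\wedge\nu. \tag{1}$$
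Both subspaces are Lagrangian. These facts are proved in [Mo1, §3, §4.1].

Norms on $\mathcal M'$ and $\mathcal A'$ will refer to $g_{\rm sf}$, and we use the operator norm for sesquilinear forms. If $b=\Phi(E,\theta)$, we write $tb=\Phi(E,t\theta)$.

#### 1.1.3 The prediction of Gaiotto–Moore–Neitzke and previous works

Our starting point is the main theorem of [Mo1].

**Theorem 1.1 (Mochizuki).** *For every compact $B\subset\mathcal A'$ there are $C,\mu>0$ such that $|g_H-g_{\rm sf}|\le Ce^{-2\mu t}$ on $\Phi^{-1}(tb)$ for $b\in B$ and $t\ge1$.*

The constant $\mu$ is not specified. Gaiotto, Moore and Neitzke [GMN1, GMN2] predict that the leading term of $g_H-g_{\rm sf}$ is built from $K_0(2t|Z_\gamma|)$, where $K_0$ is the modified Bessel function and $\gamma$ is the charge of a lightest BPS state. See [Fr, §1.4.1] for a summary.

Theorem 1.1 was preceded by [MSWW2, DN, Fr]. It has analogues in non-zero degree [Mo3] and on some singular loci [HHL].

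The closest result to ours is [Mo2], which treats rank two. Let $M$ be the length of a shortest saddle connection, normalized as in §1.2.3. For every $\kappa<M$, Mochizuki proves
$$g_H-g_{\rm sf}=g^{\rm aux}+O(e^{-2\kappa t}),\qquad g^{\rm aux}=O(e^{-\kappa t}).$$
The auxiliary term vanishes if $(E,\theta)$ has a non-degenerate symmetric pairing. In general this gives half of the predicted exponent, and [Mo2] leaves open whether $g^{\rm aux}=O(e^{-2\kappa t})$.

The predicted exponent was obtained in [FMSW] for strongly parabolic rank two bundles on the four-punctured sphere. Holdt [Ho] obtained it for a twistorial metric, without identifying that metric with $g_H$. We know of no earlier geometric exponent on $\mathcal M'$ for $n\ge3$, and of no earlier proof of the leading term on $\mathcal M'$ in any rank.

### 1.2 Main results

#### 1.2.1 Webs

A *string* is a pair $(c',c'')$ of piecewise real-analytic paths in $\Sigma_b$ with $\pi\circ c'=\pi\circ c''$. Its chain is $c'-c''$, and its *mass* is $\int|c'^*\lambda-c''^*\lambda|$. A *web* is a finite family of strings whose chains add up to a cycle. The homology class of this cycle is its *charge*.

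Let $m(\gamma)\in[0,\infty]$ be the infimum of the total masses of webs of charge $\gamma$. Then $m(\gamma)\ge|Z_\gamma(b)|$. Define
$$S_b=\{\gamma\in\Gamma_b\setminus\{0\}\mid m(\gamma)=|Z_\gamma(b)|\},\qquad M(b)=\min_{\gamma\in S_b}|Z_\gamma(b)|.$$

A web has mass $|Z_\gamma|$ exactly when $c'^*\lambda-c''^*\lambda$ has one constant phase along all its strings. This is the condition satisfied by the finite webs which represent BPS states in [GMN3], so their charges lie in $S_b$.

For non-empty compact $B\subset\mathcal A'$, put $M_B=\inf_BM$. By Lemma 2.1, $0<M_B<\infty$.

#### 1.2.2 Arbitrary rank

Let $\operatorname{Lev}f$ be the Levi form of a function $f$, with coefficients $\partial^2f/\partial z_i\partial\bar z_j$. Where $Z_\gamma\neq0$, we define locally on $\mathcal M'$
$$G_\gamma=\operatorname{Lev}\bigl(K_0(2|Z_\gamma|)\,e_\gamma\bigr).$$

**Theorem 1.2.** *There are real numbers $c_\gamma(b)$, defined for $\gamma\in S_b$ with $|Z_\gamma(b)|<2M(b)$, with the following property. Let $B\subset\mathcal A'$ be compact and $0<\kappa<2M_B$. Then there is $C>0$ such that, on $\Phi^{-1}(tb)$ for all $b\in B$ and $t\ge1$,*
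$$\Bigl|g_H-g_{\rm sf}-\sum_{\gamma\in S_b,\ |Z_\gamma(b)|<\kappa}c_\gamma(b)\,G_\gamma\Bigr|\le Ce^{-2\kappa t}, \tag{2}$$
$$|g_H-g_{\rm sf}|\le C\,t^{-1/2}e^{-2M_Bt}. \tag{3}$$

#### 1.2.3 Coefficients and optimality

Let $n=2$, and let $\lambda_1,\lambda_2$ be the eigenvalues of $\theta$. We give $X$ the singular flat metric with length element $|\lambda_1-\lambda_2|$. For trace-free $\theta$ this is $2|\det\theta|^{1/2}$.

A saddle connection $\mathfrak s$ is a geodesic segment between branch points, possibly equal, with no branch point in its interior. Its two lifts form a web. The charge $\gamma_{\mathfrak s}$ of this web is defined up to sign, and $|Z_{\gamma_{\mathfrak s}}|$ is the length $\ell(\mathfrak s)$.

**Theorem 1.3.** *Let $n=2$. Then $M(b)$ is the length of a shortest saddle connection. For $0<\kappa<2M(b)$, on $\Phi^{-1}(tb)$,*
$$g_H=g_{\rm sf}-\frac2\pi\sum_{\ell(\mathfrak s)<\kappa}\bigl(G_{\gamma_{\mathfrak s}}+G_{-\gamma_{\mathfrak s}}\bigr)+O(e^{-2\kappa t}),$$
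*where $\mathfrak s$ runs over the unoriented saddle connections for $b$.*

The form $G_\gamma$ restricts to $K_0(2|Z_\gamma|)\,dZ_\gamma\otimes d\bar Z_\gamma$ on the Hitchin section, and $-2/\pi$ is the predicted coefficient (see [Fr, §1.4.1]). Together with [Mo2], the theorem also gives $g^{\rm aux}=O(e^{-2\kappa t})$ for every $\kappa<M(b)$.

**Theorem 1.4.** *If $n=2$, then for every $b\in\mathcal A'$ there is $c>0$ such that, for large $t$,*
$$\max_{\Phi^{-1}(tb)}|g_H-g_{\rm sf}|\ge c\,t^{-1/2}e^{-2M(b)t}.$$
*If $n\ge3$, the same holds for every $b$ in a non-empty open subset of $\mathcal A'$.*

**Remark 1.5.** For $n\ge3$ we do not prove that the infimum $m(\gamma)$ is attained, and we do not identify the $c_\gamma$ with BPS indices. Some $c_\gamma$ may vanish, so (3) need not be optimal at every $b$.

### 1.3 Outline

We expand $g_H-g_{\rm sf}$ in a Fourier series along the tori $T_b$. In §3 we show that the component indexed by $\gamma\ne0$ is $\operatorname{Lev}(k_\gamma e_\gamma)$ for a function $k_\gamma$ on the base. The hyperkähler condition forces $k_\gamma(tb)$ to satisfy Bessel's equation, up to an error quadratic in $g_H-g_{\rm sf}$.

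In §4 we prove that $k_\gamma(tb)=O(e^{-2\kappa t})$ for every $\kappa<m(\gamma)$. For this we solve the Hitchin equation for all $\chi$ at once, in an algebra of Fourier series weighted by masses of strings. It follows that $K_0(2t|Z_\gamma|)$ can occur only if $\gamma\in S_b$.

In §5 we use these two facts to improve the exponent of Theorem 1.1 repeatedly. In §6 we compute coefficients from the Donaldson functional.

Several ideas come from earlier work:

- Improving an unspecified exponent by means of the hyperkähler equation is the strategy of [FMSW, §8] in real dimension four.
- The common symplectic form and interior estimates for Ricci-flat metrics are used in [Ca], also in dimension four.
- The approximate solutions are those of [MSWW1, MS].
- The weighted estimate follows Agmon's method [Ag], and §6 resembles the interaction computations of [HS].

## 2 Preliminaries

### 2.1 Symmetries

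Fix a compact set $B\subset\mathcal A'$. In §2, §3 and §5, constants $C$ are independent of $b\in B$, of $t\ge1$ and of $\gamma$, unless indicated otherwise. Put $d=\operatorname{rank}\Gamma_b$.

Over a simply connected open set $U\subset\mathcal A'$ we trivialize $\Gamma$, so that $\Phi^{-1}(U)=U\times T$. Translations by $T$ preserve $\mathcal H$, $\mathcal V$ and their complex structures. They are holomorphic isometries of $g_{\rm sf}$.

The scaling $\varphi_z(E,\theta)=(E,z\theta)$ sends $(b,\chi)$ to $(zb,\chi)$, where we identify $\Sigma_{zb}$ with $\Sigma_b$. It multiplies $Z_\gamma$ by $z$. It multiplies the horizontal part of $g_{\rm sf}$ by $|z|^2$ and preserves the vertical part. For $|z|=1$ it preserves both metrics.

Let $\iota(E,\theta)=(E^\vee,{}^t\theta)$. By relative duality and $K_{\Sigma_b}\simeq\pi^*K_X^n$, we have $\iota(b,\chi)=(b,\chi^{-1})$. This holomorphic involution also preserves both metrics.

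A horizontal vector $\nu$ is the variation of the eigenvalues of $\theta$. Adding a harmonic form $\tau\in H^{0,1}$ to the $\bar\partial$-operator of $\mathcal L_\chi$ adds $\tau-\bar\tau$ to its unitary connection. Hence
$$dZ_\gamma(\nu)=\int_\gamma\nu,\qquad \operatorname{Lev}e_\gamma(\tau,\tau)=-\Bigl|\int_\gamma\tau\Bigr|^2e_\gamma. \tag{4}$$

Put $|\gamma|=\max_{|\nu|=1}|\int_\gamma\nu|$. This is a norm on $\Gamma_b\otimes\mathbb R$ which is constant along rays. On $\Phi^{-1}(tb)$,
$$|dZ_\gamma|+|de_\gamma|\le C|\gamma|,\qquad|\operatorname{Lev}e_\gamma|\le C|\gamma|^2. \tag{5}$$
Indeed, the bounds for $e_\gamma$ hold at $t=1$ by compactness. They persist for $t\ge1$ because $\varphi_t^*e_\gamma=e_\gamma$ and $\varphi_t^*g_{\rm sf}\ge g_{\rm sf}$.

### 2.2 Masses

Let $D\subset X$ be the branch locus of $\Sigma_b$. Let $N$ be a union of disjoint closed coordinate discs $X_P$ centred at the points $P\in D$. Its preimage is a union of discs. Hence there are closed real $1$-forms $\zeta_1,\dots,\zeta_d$ which vanish near $\pi^{-1}(N)$ and represent a basis of $H^1(\Sigma_b,\mathbb R)$.

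**Lemma 2.1.** *We have $|\gamma|\le Cm(\gamma)$. The minimum defining $M(b)$ exists, and $0<M_B<\infty$.*

**Proof.** Outside $N$ the differences of the eigenvalues are bounded away from zero. Thus $|c'^*\zeta_j-c''^*\zeta_j|\le C|c'^*\lambda-c''^*\lambda|$ on every string, which gives the inequality at $b$. The covering over $X\setminus N$ does not change when $b$ is slightly moved. So the same forms give a locally uniform constant.

It remains to show that $S_b\ne\emptyset$. Normalize a component of $\Sigma_b\times_X\Sigma_b$ other than the diagonal. The difference of the two pull-backs of $\lambda$ is a non-zero holomorphic $1$-form on it. The flat metric of any such form has a closed regular geodesic [Ma]. This geodesic is a web of constant phase, and its charge lies in $S_b$. ∎

The *cost* of a string is the mass of its part over $X\setminus N$. Define $m_N(\gamma)$ in the same way as $m(\gamma)$, with cost in place of mass.

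**Lemma 2.2.** *Fix $b$ and $\delta>0$. If the discs are sufficiently small, then $m\le(1+\delta)^2m_N$.*

**Proof.** Let $z$ be a coordinate at $P\in D$. Write a difference of two distinct eigenvalues as $a(z)dz$. Its Puiseux expansion gives $|a|=c|z|^q(1+o(1))$, with $c>0$ and $q\ge0$. Hence there is $r_1>0$ such that $|a(uz)|\le(1+\delta)|a(z)|$ for $|z|\le r_1$ and $0\le u\le1$.

For $r\le r_1$ put
$$\beta(r)=\max\{0,\ 1+(\delta/n!)\log(r/r_1)\}^{n!}.$$
The maps $z\mapsto\beta(|z|)z$, extended by the identity, define a self-map of $X$. In the coordinate $z$ its derivative has norm at most $1+\delta$. It lifts to a self-map of $\Sigma_b$ homotopic to the identity.

The lift sends a web to a web of the same charge. It multiplies mass densities by at most $(1+\delta)^2$, and annihilates them over $\{\beta=0\}$. It suffices to take $N\subset\{\beta=0\}$. ∎

## 3 Fourier components of the Hitchin metric

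Put
$$A=g_H-g_{\rm sf},\qquad \epsilon(b)=\max_{\Phi^{-1}(b)}|A|,\qquad A_\gamma=\int_T\overline{\chi(\gamma)}\,\chi^*A\,d\chi,$$
where $d\chi$ is the normalized Haar measure. Then $|A_\gamma|\le\epsilon$. Since both metrics are Kähler, each $A_\gamma$ corresponds to a closed complex $(1,1)$-form.

By Theorem 1.1, we can choose $t_0\ge1$ such that $\epsilon(tb)\le1/2$ for $t\ge t_0$ and $b$ in a neighbourhood of $B$.

### 3.1 Potentials

**Lemma 3.1.** *For $\gamma\ne0$ there is a unique smooth function $k_\gamma$ on $U$ with $A_\gamma=\operatorname{Lev}(k_\gamma e_\gamma)$. It is real and invariant under the local $U(1)$-action. At $tb$ it satisfies $|k_\gamma|\le\epsilon/|\gamma|^2$ and $|dk_\gamma|\le C_\gamma\epsilon$.*

**Proof.** Let $\omega$ be the $(1,1)$-form of $A_\gamma$, normalized so that $\operatorname{Lev}$ corresponds to $\partial\bar\partial$. On a fibre, $\omega=e_\gamma\omega_0$ with $\omega_0$ translation invariant. Closedness gives
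$$\partial\log e_\gamma\wedge\omega_0=\bar\partial\log e_\gamma\wedge\omega_0=0.$$
So $\omega_0$ is a multiple of $\partial\log e_\gamma\wedge\bar\partial\log e_\gamma$. Thus there is a unique $k_\gamma$ for which $\omega'=\omega-\partial\bar\partial(k_\gamma e_\gamma)$ restricts to zero on all fibres.

Choose a generator $v$ of the $T$-action with $ve_\gamma=\sqrt{-1}e_\gamma$. The contraction of $\omega'$ with $v$ equals $e_\gamma\Phi^*\eta$ for a $1$-form $\eta$ on $U$. Cartan's formula gives $\sqrt{-1}\omega'=d(e_\gamma\Phi^*\eta)$. The $(2,0)$- and $(0,2)$-parts of the right side must vanish. Contracting them with vertical vectors gives $\eta=0$, so $\omega'=0$.

Uniqueness gives the $U(1)$-invariance. Since $A$ is Hermitian and $\iota$-invariant, uniqueness also gives $\bar k_\gamma=k_{-\gamma}=k_\gamma$. The bound on $k_\gamma$ follows from (4). The bound on $dk_\gamma$ follows from (5) and
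$$A_\gamma(\nu,\tau)=\partial k_\gamma(\nu)\,\bar\partial e_\gamma(\bar\tau)+k_\gamma\operatorname{Lev}e_\gamma(\nu,\tau).\qquad∎$$

**Lemma 3.2.** *For every $j$, we have $|A_\gamma|\le C_j|\gamma|^{-j}$ on $\Phi^{-1}(tb)$ for $\gamma\neq0$ and $t\ge t_0$.*

**Proof.** We use the following interior estimate [SW]. If a Ricci-flat Kähler metric on a Euclidean ball is uniformly equivalent to the Euclidean metric, then each derivative of its coefficients is bounded on the half ball. The bound depends only on the order, the dimension, the radius and the equivalence constant.

Cover $\Phi^{-1}(B)$ by finitely many small holomorphic charts $(z,v)$, where $z$ is a coordinate system on the base. In the coordinates $(tz,v)$, the metrics $\varphi_t^*g_{\rm sf}$ and $\varphi_t^*g_H$ are uniformly equivalent to the Euclidean metric. So the coefficients of $\varphi_t^*g_H$ have uniformly bounded $v$-derivatives of every order.

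Take a $T$-invariant $g_{\rm sf}$-orthonormal frame $\nu_i\in\mathcal H$, $\tau_i\in\mathcal V$. The frame $t^{-1}\nu_i,\tau_i$ is orthonormal for $\varphi_t^*g_{\rm sf}$, and its components in the coordinates $(tz,v)$ have bounded $v$-derivatives. The matrix of $\varphi_t^*A$ in this frame is therefore bounded in $C^j(T)$, which bounds its Fourier coefficients. ∎

### 3.2 The hyperkähler condition

**Proposition 3.3.** *At $tb$, for $t\ge t_0$ and $\gamma\ne0$,*
$$|A_0|\le C\epsilon^2,\qquad\bigl|\operatorname{Lev}k_\gamma-k_\gamma\,dZ_\gamma\otimes d\bar Z_\gamma\bigr|\le C\epsilon^2. \tag{6}$$

**Proof.** The map $Ju=(u^{0,1})^\dagger-(u^{1,0})^\dagger$ preserves harmonic forms and their norms, and $g_H(u,v)=2\sqrt{-1}\,\Omega(u,Jv)$. Hence $2\Omega$ identifies the tangent space isometrically with its dual, for the metric $g_H$.

Since $\mathcal V$ is Lagrangian, $2\Omega$ induces an isometry $T\mathcal M'/\mathcal V\simeq\mathcal V^\vee$. For $\nu\in\mathcal H$, let $\nu^*\in\mathcal V$ be the vector given by the conjugate $1$-form. By (1),
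$$\min_{\tau\in\mathcal V}g_H(\nu+\tau,\nu+\tau)=\max_{0\ne\tau\in\mathcal V}\frac{|g_{\rm sf}(\tau,\nu^*)|^2}{g_H(\tau,\tau)}.$$
For $|\nu|=1$, the left side is $1+A(\nu,\nu)+O(\epsilon^2)$, and the right side is $1-A(\nu^*,\nu^*)+O(\epsilon^2)$. Taking Fourier coefficients gives
$$|A_\gamma(\nu,\nu)+A_\gamma(\nu^*,\nu^*)|\le C\epsilon^2|\nu|^2\qquad(\gamma\in\Gamma). \tag{7}$$

Let $\gamma\ne0$. The horizontal leaves and the fibres are complex submanifolds. By (4), the two terms in (7) are therefore $e_\gamma\operatorname{Lev}k_\gamma(\nu,\nu)$ and $-e_\gamma k_\gamma|dZ_\gamma(\nu)|^2$. Polarization gives the second inequality in (6).

Now consider $A_0$. Since $A$ is closed, the class in $H^2(T)$ of its restriction to $\Phi^{-1}(tb)$ is independent of $t$. It is zero by Theorem 1.1. The invariant representative of this class is the vertical block of $A_0$, which therefore vanishes. By (7), the horizontal block is $O(\epsilon^2)$. The mixed blocks vanish because $\iota$ preserves $A_0$ and acts by $1$ on $\mathcal H$ and by $-1$ on $\mathcal V$. ∎

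### 3.3 Restriction to a ray

We regard holomorphic $1$-forms on $\Sigma_b\simeq\Sigma_{tb}$ as tangent vectors at $tb$. The velocity of $z\mapsto zb$ is then the Liouville form $\lambda$ of $\Sigma_b$. Put $k(t)=k_\gamma(tb)$. Since $k_\gamma(zb)$ depends only on $|z|$, evaluating (6) on $(\lambda,\lambda)$ gives
$$\bigl|k''+t^{-1}k'-4|Z_\gamma(b)|^2k\bigr|\le C\epsilon(tb)^2. \tag{8}$$

The next lemma recovers the whole tensor from an estimate on the ray.

**Lemma 3.4.** *Let $\gamma\neq0$ and $\kappa>0$. Let $f$ be a smooth real $U(1)$-invariant function near the ray $\{tb\mid t\ge t_0\}$. Suppose that, along the ray, $t|df|\to0$ and*
$$|f|+\bigl|\operatorname{Lev}f-f\,dZ_\gamma\otimes d\bar Z_\gamma\bigr|\le C_0e^{-2\kappa t}.$$
*Then $|\operatorname{Lev}(fe_\gamma)|\le C_\kappa C_0|\gamma|^3e^{-2\kappa t}$ on $\Phi^{-1}(tb)$.*

**Proof.** By (5), $|\operatorname{Lev}f|\le CC_0|\gamma|^2e^{-2\kappa t}$. Differentiate $f(zb')$ in $b'$ along $\nu$, and in $\bar z$. The $U(1)$-invariance gives
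$$\frac d{dt}\bigl(t\,\partial f_{tb}(\nu)\bigr)=2t\operatorname{Lev}f_{tb}(\nu,\lambda).$$
Integration from $\infty$ gives $|df|\le C_\kappa C_0|\gamma|^2e^{-2\kappa t}$. The claim follows from the Leibniz rule and (5). ∎

### 3.4 The energy

Let $\mathcal E=2\sqrt{-1}\int_X\operatorname{tr}(\theta\wedge\theta_h^\dagger)$, and write $\mathcal E=\sum_\gamma\mathcal E_\gamma e_\gamma$.

**Lemma 3.5.** *For $\gamma\ne0$, we have $\mathcal E_\gamma(tb)=\frac t2\frac d{dt}k_\gamma(tb)$.*

**Proof.** Let $\xi$ be the holomorphic generator of the scaling action. It is horizontal and is represented by the cocycle $\theta$.

A harmonic form $u$ is an infinitesimal deformation of the solution with $h$ fixed, and it is orthogonal to coboundaries. Hence
$$\partial\mathcal E(u)=(u,\theta)_{L^2}=g_H(u,\xi),$$
which is the moment map identity of [Hi]. For vertical $u$, the right side equals $A(u,\xi)$. Its $\gamma$-component is $(\bar\xi k_\gamma)\,\partial e_\gamma(u)$. Thus $\mathcal E_\gamma=\bar\xi k_\gamma$, and the claim follows from $U(1)$-invariance. ∎

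## 4 Fourier components of large-scale solutions

In this section $b$ is fixed. Constants may depend on $b$ and on the auxiliary choices, but not on $t$ or $\chi$. We shall prove the following estimate.

**Proposition 4.1.** *If $\gamma\ne0$ and $0<\kappa<m(\gamma)$, then $k_\gamma(tb)=O(e^{-2\kappa t})$.*

### 4.1 Approximate solutions

Let $(E,\theta)$ be the point $\chi=1$, and let $h_\infty$ be its limiting configuration [Mo1, §1.2.2]. This is a flat metric over $X\setminus D$ for which the eigenlines are orthogonal. Its determinant extends to a flat metric over $X$.

Over $X_P$ we have $E=\bigoplus_{Q\in\pi^{-1}(P)}E_Q$, according to the components of $\pi^{-1}(X_P)$. Put $F(h)=R(h)+t^2[\theta,\theta_h^\dagger]$, and fix a conformal metric on $X$.

An *approximate solution of order $\varepsilon>0$* is a smooth family of metrics $\tilde h_t$ on $E$ with the following properties.

- We have $\tilde h_t=h_\infty$ outside a fixed compact subset of the interior of $N$, and $\det\tilde h_t=\det h_\infty$.
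- The summands $E_Q$ are orthogonal over each $X_P$.
- We have $|\theta|_{\tilde h_t}\le C$ and $|F(\tilde h_t)|_{\tilde h_t}\le Ce^{-\varepsilon t}$.

For every $N$, such a family exists for some $\varepsilon$. Indeed, let $h_{P,t}$ solve $F(h)=0$ on $X_P$ with boundary value $h_\infty$. The solution exists and is unique [Do]. By uniqueness it is block diagonal and has determinant $\det h_\infty$.

By [MS] (see also [Mo1, §1.2.3–1.2.4]), $h_{P,t}$ converges exponentially to $h_\infty$, with all derivatives, on an interior annulus. Also $|\theta|_{h_{P,t}}$ is bounded on interior compact sets [Mo4, Proposition 2.1]. Cutting off $\log(h_\infty^{-1}h_{P,t})$ on the annulus gives $\tilde h_t$.

Locally, $E_\chi$ is obtained from $E$ by tensoring each eigenline, or each $E_Q$, with a flat Hermitian line. So $\tilde h_t$ induces a metric on every $E_\chi$. These bundles form a smooth bundle over $X\times T$. From now on, adjoints and the connection $\nabla=\partial+\bar\partial$ along $X$ refer to this metric. The curvature of $\nabla$ is $O(t^2)$.

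### 4.2 Weighted norms

For $x\in X$, let $\mathcal P_x$ be the set of homology classes, with fixed endpoints, of paths in $\Sigma_b$ between points of $\pi^{-1}(x)$. For $p\in\mathcal P_x$, let $m_N(p)$ be the infimum of the costs of finite families of strings whose total chain represents $p$. This function has three properties:

- It is subadditive under composition of paths.
- It equals $m_N(\gamma)$ on a loop of class $\gamma$.
- If the endpoints of $p$ are moved along a string, it changes by at most the cost of that string.

Fix $0<\alpha<1$ and $R>0$, and put
$$\rho(p)=\alpha\min\{m_N(p),R\},\qquad\langle p\rangle=1+\sum_j\Bigl|\int_p\zeta_j\Bigr|,\qquad w(p)=e^{2t\rho(p)}\langle p\rangle^d.$$
The weight $w(p)$ does not change as $x$ moves in $N$. On a loop of class $\gamma$ it is a constant $w(\gamma)$, and $w(0)=1$.

Outside $N$, let $a\,dz$ be the difference of the eigenvalues at the endpoints of $p$. Here $z$ is chosen so that the conformal metric is $|dz|^2$ at $x$. The weight is Lipschitz in $x$, and almost everywhere
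$$|d\log w(p)|\le(2\alpha t+C)|a|. \tag{9}$$

Let $s$ be a section of $\operatorname{End}E_\chi$ over $X\times T$. Its Fourier expansion in $\chi$ has the intrinsic form
$$s(x,\chi)=\sum_ps_p(x)\otimes\chi(p),$$
where $\chi(p)$ is parallel transport in $\mathcal L_\chi$ along $p$. For $x\notin N$, the sum is over $\mathcal P_x$, and $s_p$ is a homomorphism between the corresponding eigenlines of $E$. For $x\in X_P$, the sum is over $\mathcal P_P$, and $s_p$ is a homomorphism between the corresponding blocks $E_Q$.

The components are orthogonal in $L^2(T)$. The operators $\nabla$, $\operatorname{ad}\theta$ and $\operatorname{ad}\theta^\dagger$ act on each of them separately.

Let $W$ be the operator which multiplies $s_p$ by $w(p)$. The two descriptions of $W$ agree along $\partial N$. Since $w(\gamma)$ does not depend on the base point of the loop, $W$ preserves trace-free sections. Put
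$$|s|_w^2=\sum_pw(p)^2|s_p|^2,\qquad\|s\|_j^2=\sum_{i\le j}\int_X|\nabla^is|_w^2.$$
The sections $\mathrm{id}$, $\theta$, $\theta^\dagger$ and $F(\tilde h_t)$ have components only at constant paths. Their weighted norms are thus the ordinary ones.

**Lemma 4.2.** *At each point of $X$,*
$$|ss'|_w\le C|s|_w|s'|_w,\qquad\sup_\chi|s|\le C|s|_w,\qquad|(\operatorname{tr}s)_\gamma|\le Ce^{-2t\rho(\gamma)}|s|_w,$$
*where the subscript $\gamma$ denotes a Fourier coefficient. Moreover,*
$$\sup_X|s|_w+\bigl\||\nabla s|_w+t|s|_w\bigr\|_{L^4(X)}\le Ct^2\|s\|_2.$$

**Proof.** The vectors $(\int_p\zeta_j)_j$ run through at most $n^2$ translates of a lattice. Hence $\sum_p\langle p\rangle^{-2d}\le C$, and the Cauchy–Schwarz inequality gives $\sum_pe^{2t\rho(p)}|s_p|\le C|s|_w$. Subadditivity gives
$$w(pq)\le2^d\bigl(w(p)e^{2t\rho(q)}+e^{2t\rho(p)}w(q)\bigr).$$
The product estimate follows from Young's inequality $\ell^2*\ell^1\subset\ell^2$. The other two pointwise estimates are immediate.

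By (9), $\bigl|d|v|_w\bigr|\le|\nabla v|_w+Ct|v|_w$ for $v=s$ and $v=\nabla s$. The last estimate follows from the scalar embeddings $W^{1,2}\subset L^4$ and $W^{1,4}\subset L^\infty$. ∎

### 4.3 The linearized equation

Put $D''=\bar\partial+t\operatorname{ad}\theta$ and $D'=\partial+t\operatorname{ad}\theta^\dagger$. Let $L=D'^*D'+D''^*D''$. Its quadratic form is
$$q(u)=\|\nabla u\|^2+t^2\|[\theta,u]\|^2+t^2\|[\theta^\dagger,u]\|^2,$$
where norms without a subscript are unweighted $L^2$-norms.

**Lemma 4.3.** *For each $\chi$ and each trace-free section $u$ of $\operatorname{End}E_\chi$, we have $\|u\|^2\le Cq(u)$.*

**Proof.** Over $X_0=X\setminus N$, the off-diagonal part of $u$ is bounded by $C|[\theta,u]|$. The diagonal part is a function of mean zero on the connected surface $\pi^{-1}(X_0)$, and its derivative is bounded by $|\nabla u|$. The Poincaré inequality gives $\|u\|^2_{L^2(X_0)}\le Cq(u)$.

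Now apply Kato's inequality and the scalar estimate $\|v\|_{L^2(X)}\le C(\|dv\|_{L^2(X)}+\|v\|_{L^2(X_0)})$ to $v=|u|$. ∎

Let $\mathcal B_j$ be the completion of the smooth trace-free sections over $X\times T$ in the norm $\|\cdot\|_j$.

**Lemma 4.4.** *For large $t$, the operator $L^{-1}:\mathcal B_0\to\mathcal B_2$ has norm at most $Ct^2$.*

**Proof.** By Lemma 4.3, $L$ is a smooth family of invertible elliptic operators parametrized by $T$. So $L^{-1}$ preserves smooth trace-free sections, and it suffices to prove an a priori estimate.

Let $s$ be smooth and trace-free, and put $u=Ws$. Integration by parts over $X\times T$ gives
$$\operatorname{Re}(WLs,u)=q(u)-\|(d\log w)u\|^2.$$
Outside $N$, the two commutator terms of $q$ contribute $4t^2|a|^2|u_p|^2$ for each $p$. Over $N$ we have $d\log w=0$. By (9), the right side is at least $\frac12(1-\alpha^2)q(u)$ for large $t$. Lemma 4.3 now gives
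$$\|s\|_0\le C\|Ls\|_0,\qquad\|\nabla s\|_0\le Ct\|Ls\|_0.$$

The bounds on $\theta$ and on the curvature imply
$$|\nabla^{0,1}\partial s|_w+|\nabla^{1,0}\bar\partial s|_w\le C(|Ls|_w+t^2|s|_w).$$
For an endomorphism-valued $1$-form $v$, the Weitzenböck formula gives
$$\bigl|\,\|\nabla^{1,0}v\|^2-\|\nabla^{0,1}v\|^2\bigr|\le Ct^2\|v\|^2.$$
Apply this to $v=W\partial s$ and $v=W\bar\partial s$, using $|d\log w|\le Ct$. We obtain
$$\|\nabla^2s\|_0\le C\bigl(\|Ls\|_0+t\|\nabla s\|_0+t^2\|s\|_0\bigr)\le Ct^2\|Ls\|_0.\qquad∎$$

### 4.4 Proof of Proposition 4.1

Let $\Lambda$ denote division by the area form, and put $f=2\sqrt{-1}\Lambda F(\tilde h_t)$. For self-adjoint trace-free $s$, we have $F(\tilde h_te^s)=F(\tilde h_t)+D''(e^{-s}D'e^s)$. The Kähler identities [Si, Lemma 3.1] then give
$$2\sqrt{-1}\Lambda\,e^{s/2}F(\tilde h_te^s)e^{-s/2}=f+Ls+Q(s), \tag{10}$$
where $Q$ collects the terms of degree at least two in $s$. Each of $f$, $Ls$ and $Q(s)$ is self-adjoint and trace-free.

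The series $Q(s)$ comes from expanding exponentials. Apart from powers of $s$, each term contains one factor $f$, or one factor $D''D's$, or the two factors $D's$ and $D''s$. Lemma 4.2 therefore gives
$$\|Q(s)-Q(s')\|_0\le Ct^4(\|s\|_2+\|s'\|_2)\|s-s'\|_2 \tag{11}$$
whenever $\|s\|_2,\|s'\|_2\le t^{-2}$.

We have $\|f\|_0\le Ce^{-\varepsilon t}$. Hence, for large $t$, the map $s\mapsto-L^{-1}(f+Q(s))$ is a contraction of a ball in the self-adjoint part of $\mathcal B_2$. Its fixed point satisfies
$$s=-L^{-1}(f+Q(s)),\qquad\|s\|_2\le Ct^2e^{-\varepsilon t}. \tag{12}$$
By elliptic regularity, $h_t=\tilde h_te^s$ is a smooth harmonic metric of $(E_\chi,t\theta)$ for every $\chi$. Consequently
$$\mathcal E(tb,\chi)=2\sqrt{-1}\,t^2\int_X\operatorname{tr}(\theta\wedge e^{-s}\theta^\dagger e^s).$$
Lemma 4.2 gives $|\mathcal E_\gamma(tb)|\le Ct^2e^{-2t\rho(\gamma)}$.

By Lemma 2.2, we can choose $N$, $\alpha$ and $R$ so that $\rho(\gamma)>\kappa$. Since $k_\gamma(tb)\to0$, integrating the identity of Lemma 3.5 from $\infty$ proves the proposition. ∎

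## 5 Comparison of the two metrics

### 5.1 Improvement of the exponent

**Proposition 5.1.** *Suppose that $\epsilon(tb)\le Ce^{-2\mu t}$ for $b\in B$ and $t\ge1$, where $\mu>0$. Then the limit*
$$c_\gamma(b)=\lim_{t\to\infty}\frac{k_\gamma(tb)}{K_0(2t|Z_\gamma(b)|)} \tag{13}$$
*exists for $\gamma\in S_b$ with $|Z_\gamma(b)|<2\mu$. For every $0<\kappa<2\mu$, the estimate (2) holds, and the sum in (2) is bounded by $Ct^{-1/2}e^{-2M_Bt}$.*

**Proof.** Choose $\kappa<\kappa_1<\kappa_2<2\mu$. For $\gamma\ne0$, put $a=|Z_\gamma(b)|$ and $k(t)=k_\gamma(tb)$. By (8) and Lemma 3.1,
$$k''+t^{-1}k'-4a^2k=g,\qquad|g|\le Ce^{-4\mu t},\qquad|k|\le Ce^{-2\mu t}.$$

*The case $a\ge\kappa_2$.* The operator on the left sends $e^{-2\kappa_1t}$ to a function which is at most $-4(\kappa_2^2-\kappa_1^2)e^{-2\kappa_1t}$. The maximum principle on $[t_0,\infty)$ gives $|k|\le Ce^{-2\kappa_1t}$. In this case we put $c=0$.

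*The case $a<\kappa_2$.* The operator
$$(\mathcal Ig)(t)=\int_t^\infty u\log(u/t)\,g(u)\,du$$
is a right inverse of $\partial_t^2+t^{-1}\partial_t$. We have $u\log(u/t)\le(u-t)+(u-t)^2/t$. Hence, for the norm $\sup_{t\ge t_0}e^{4\mu t}|g|$, the operator norm of $\mathcal I$ is at most $(4\mu)^{-2}+C/t_0$.

After increasing $t_0$, we have $4\kappa_2^2\|\mathcal I\|<1$. Then $\tilde k=(1-4a^2\mathcal I)^{-1}\mathcal Ig$ solves the same equation as $k$, and $|\tilde k|\le Ce^{-4\mu t}$.

The difference $k-\tilde k$ solves the homogeneous equation and tends to zero. If $a=0$, it vanishes, and we put $c=0$. If $a>0$, it equals $cK_0(2at)$ for some $c$. Evaluating at $t_0$ gives $|c|\le C$. Since $\kappa_2$ can be arbitrarily close to $2\mu$, this proves the existence of (13).

Recall that $K_0(x)\sim\sqrt{\pi/2x}\,e^{-x}$. If $c\ne0$, Proposition 4.1 forces $m(\gamma)\le a$, so $\gamma\in S_b$.

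*Summation.* In both cases we apply Lemma 3.4 to $k_\gamma-cK_0(2|Z_\gamma|)$, omitting the last term when $c=0$. Its hypotheses follow from Lemma 3.1, (6) and the identity
$$\operatorname{Lev}K_0(2|Z_\gamma|)=K_0(2|Z_\gamma|)\,dZ_\gamma\otimes d\bar Z_\gamma.$$
We obtain
$$|A_\gamma-cG_\gamma|\le C|\gamma|^3e^{-2\kappa_1t}.$$

Put $\delta=2(\kappa_1-\kappa)/(d+3)$. The sum of these bounds over $0<|\gamma|\le e^{\delta t}$ is $O(e^{-2\kappa t})$. By Lemma 3.2, the sum of $|A_\gamma|$ over $|\gamma|>e^{\delta t}$ is also $O(e^{-2\kappa t})$. By (6), so is $A_0$.

By Lemma 2.1, the classes with $c\ne0$ have bounded norm. Their number is thus bounded, and they lie in the first range for large $t$. For these classes, (5) gives
$$|G_\gamma|\le Ct^{-1/2}e^{-2at},\qquad a\ge M_B.$$
Those with $a\ge\kappa$ can be absorbed in the remainder. This proves the claims for large $t$. For bounded $t$ they hold after enlarging $C$. ∎

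### 5.2 Proof of Theorem 1.2

By Theorem 1.1, the hypothesis of Proposition 5.1 holds for some $\mu>0$. Taking $\kappa=3\mu/2$, we see that it also holds with $\mu$ replaced by $\min\{M_B,3\mu/2\}$. After finitely many steps it holds with $\mu=M_B$.

Proposition 5.1 now gives (2) for every $\kappa<2M_B$. Taking $\kappa>M_B$ gives (3). The coefficients (13) are real and do not depend on $B$. ∎

## 6 Computation of coefficients

In §6.1–6.4 we assume $n=2$ and fix $b$. Let $M$ denote the length of a shortest saddle connection. For $0<\delta<M/10$, let $X_P$ be the disc of radius $\delta$ about $P$ in the metric $|\lambda_1-\lambda_2|$. We choose the conformal metric of §4 to agree with this flat metric outside the discs of radius $\delta/2$.

### 6.1 Masses in rank two

**Lemma 6.1.** *We have $M(b)=M$. For $\gamma\ne0$,*
$$m_N(\gamma)\ge\min\{|Z_\gamma|-2\delta,\ 2M-4\delta\}.$$

**Proof.** Let $c^*$ denote the image of a path $c$ under the sheet involution. After subdividing a web and discarding strings with $c'=c''$, we may assume that all strings have the form $(c,c^*)$.

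Replacing $c$ by the reverse of $c^*$ does not change the chain. Since the total boundary is zero, we can concatenate strings until each $c$ is a loop or joins ramification points. Each string is then a web by itself.

If such a string has non-zero charge, then $c$ is not homotopic to a constant path. Its geodesic representative for the flat metric on $\Sigma_b$ can be taken to be a non-empty chain of saddle connections. So its mass is at least $M$. Conversely, $\gamma_{\mathfrak s}\in S_b$ for every saddle connection $\mathfrak s$. Thus $M(b)=M$.

Whenever $c$ enters or leaves $\pi^{-1}(N)$, insert a radial detour to the ramification point and back, and cut there. This changes neither the total charge nor the cost. The pieces lying entirely over $N$ have charge zero. Every other piece has mass at most its cost plus $2\delta$.

If at least two pieces have non-zero charge, the total cost is at least $2M-4\delta$. If only one does, the cost is at least $|Z_\gamma|-2\delta$. ∎

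### 6.2 The fiducial solution

At $\chi=1$ we have $E=K_X^{1/2}\oplus K_X^{-1/2}$. The endomorphism $\sigma=\operatorname{diag}(-1,1)$ is self-adjoint and parallel for $h_\infty$, and it exchanges the two eigenlines. For a real function $u$, a direct computation in the flat metric gives
$$2\sqrt{-1}\Lambda F(h_\infty e^{u\sigma})=(-\Delta u+2t^2\sinh2u)\,\sigma. \tag{14}$$

Let $r$ be the distance from $P$. We use the fiducial solution of [MTW, MSWW1], normalized as in [Fr, §1.4.2]. It is given by a function $\psi$ on $(0,\infty)$ with
$$\psi''+x^{-1}\psi'=\tfrac12\sinh2\psi,\qquad\psi(x)\sim\pi^{-1}K_0(x)\quad(x\to\infty),$$
such that $h_\infty\exp(\psi(2tr)\sigma)$ extends across $P$ as a smooth harmonic metric. The nonlinear part of the equation is cubic. Variation of constants therefore shows that $\psi-\pi^{-1}K_0$ and its first two derivatives are $O(e^{-3x})$.

Choose a cut-off function $\beta(r)$ equal to $1$ for $r\le0.9\delta$ and to $0$ for $r\ge0.95\delta$. By (14), the metrics
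$$\tilde h_t=h_\infty\exp\bigl(\beta(r)\psi(2tr)\sigma\bigr)$$
form an approximate solution of order $\varepsilon=5\delta/3$.

Fix $\gamma\in S_b$ with $a=|Z_\gamma(b)|<2M$. Choose $\delta$ so small that $a<2M-6\delta$. In §4.2 take $R=2M$. By Lemma 6.1, $m_N(\gamma)\ge a-2\delta$. Hence, for $\alpha$ close to $1$,
$$3\varepsilon+2\rho(\gamma)>2a,\qquad4(M-3\delta)>2a. \tag{15}$$
We write $x\equiv y$ if $x-y=O(e^{-2a't})$ for some $a'>a$.

### 6.3 The Donaldson functional

Put $\langle u,v\rangle=\int_X\operatorname{tr}(uv)$, regarded as a function of $\chi$. By Lemma 4.2,
$$|\langle u,v\rangle_\gamma|\le Ce^{-2t\rho(\gamma)}\|u\|_0\|v\|_0. \tag{16}$$

**Lemma 6.2.** *We have $k_\gamma(tb)\equiv-\frac12\langle L^{-1}f,f\rangle_\gamma$.*

**Proof.** The $1$-form $2\sqrt{-1}\int_X\operatorname{tr}(h^{-1}\dot h\,F(h))$ on the space of metrics is closed [Si, §5]. Let $\mathcal D(t,\chi)$ be its integral from $\tilde h_t$ to $h_t$. The commutator in $F$ contributes
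$$t^2\|\theta\|^2_{h_t}-t^2\|\theta\|^2_{\tilde h_t}$$
to $\mathcal D$, where $\|\theta\|_h^2=2\sqrt{-1}\int_X\operatorname{tr}(\theta\wedge\theta_h^\dagger)$. This is the only explicit dependence on $t$.

Differentiate $\mathcal D$ in $t$. The variation of $h_t$ contributes zero, because $F(h_t)=0$. The terms involving only $\tilde h_t$ are independent of $\chi$. Thus $\frac t2\partial_t\mathcal D_\gamma=\mathcal E_\gamma(tb)$.

Integrating along the path $\tilde h_te^{us}$ and using (10) and (12), we get
$$\begin{aligned}\mathcal D&=\langle f,s\rangle+\tfrac12\langle Ls,s\rangle+\int_0^1\langle Q(us),s\rangle\,du\\&=-\tfrac12\langle L^{-1}f,f\rangle+\tfrac12\langle L^{-1}Q(s),Q(s)\rangle+\int_0^1\langle Q(us),s\rangle\,du.\end{aligned}$$
In particular $\mathcal D\to0$, so $\mathcal D_\gamma=k_\gamma(tb)$ by Lemma 3.5.

By (11), (12) and (16), the $\gamma$-coefficients of the last two terms are bounded by a power of $t$ times $e^{-(3\varepsilon+2\rho(\gamma))t}$. They are negligible by (15). ∎

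### 6.4 Proof of Theorem 1.3

#### 6.4.1 An approximation to $L^{-1}f$

The universal cover $\tilde X$ with the flat metric is a CAT(0) space, and its branch points are at mutual distance at least $M$. For such a point $P$, let $r_P$ be the distance from $P$. The ball $\{r_P<M\}$ is a flat cone of angle $3\pi$.

The spectral cover of this ball is a disc. Over the ball, $\operatorname{End}E_\chi$ is therefore canonically identified with $\operatorname{End}E$. Let $\sigma_P$ correspond to $\sigma$ under this identification.

Put $v(r)=\pi^{-1}K_0(2tr)$. Choose a cut-off function $\eta(r)$ equal to $1$ for $r\le M-3\delta$ and to $0$ for $r\ge M-2\delta$. Define
$$s_0=\sum_P\bigl((1-\beta)\eta v\bigr)(r_P)\,\sigma_P,\qquad R_2=\sum_Py(r_P)\,\sigma_P,\qquad y=(-\Delta+4t^2)\bigl((\eta-1)v\bigr).$$
Both sums are locally finite and descend to $X$. The function $y$ is supported in $[M-3\delta,M-2\delta]$, and $|y|\le Ct^2e^{-2(M-3\delta)t}$.

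Outside $N$ we have $Ls_0=R_2$. Over $X_P$, only the term of $s_0$ indexed by $P$ is present. Hence $R_1=f+Ls_0-R_2$ is supported in the annuli $0.9\delta\le r\le\delta$, and it has components only at constant paths.

On these annuli, $\beta\psi(2tr)+(1-\beta)v=v+\beta(\psi(2tr)-v)$. Formula (14) and its linearization then give
$$\|R_1\|_0\le Ct^2e^{-5.4\delta t}\le Ce^{-3\varepsilon t}.$$

Put $f'=f-R_1=R_2-Ls_0$. By (15) and (16), $\langle L^{-1}f,f\rangle_\gamma\equiv\langle L^{-1}f',f'\rangle_\gamma$. Moreover,
$$\langle L^{-1}f',f'\rangle=\langle L^{-1}R_2,R_2\rangle-\langle R_2,s_0\rangle-\langle f',s_0\rangle.$$
The first term on the right is $O(t^4e^{-4(M-3\delta)t})$ by Lemma 4.3. The last is independent of $\chi$, because $f'$ is supported in $N$. Lemma 6.2 now gives
$$k_\gamma(tb)\equiv\tfrac12\langle R_2,s_0\rangle_\gamma. \tag{17}$$

#### 6.4.2 The contribution of a saddle connection

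The function $\langle R_2,s_0\rangle$ is the sum, over ordered pairs $(P,P')$ modulo $\pi_1(X)$, of the integrals
$$\int_{\tilde X}y(r_P)\,\bigl((1-\beta)\eta v\bigr)(r_{P'})\operatorname{tr}(\sigma_P\sigma_{P'}). \tag{18}$$
The terms with $P=P'$ are independent of $\chi$. Among the others, only pairs at distance $\ell<2M$ contribute. The geodesic joining such a pair is a single saddle connection $\mathfrak s$.

Develop the two balls of radius $M$ along $\mathfrak s$. This embeds the planar lens $\{|z|<M,\ |z-\ell|<M\}$ in their intersection, with $r_P=|z|$ and $r_{P'}=|z-\ell|$. The image is open and closed in the intersection. The intersection is convex, so it equals the image.

On the lens, $\sigma_P$ is $\sigma$ tensored with parallel transport in $\mathcal L_\chi$ from one sheet to the other through the point over $P$. The same holds for $P'$. Since $\sigma^2=1$,
$$\operatorname{tr}(\sigma_P\sigma_{P'})=\chi(\gamma_{\mathfrak s})+\chi(\gamma_{\mathfrak s})^{-1}.$$

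On the support of $y(r_P)$ we have $r_{P'}\ge2\delta$, so $\beta(r_{P'})=0$. Removing the factor $\eta(r_{P'})$ and integrating over the whole plane changes (18) by $O(t^2e^{-4(M-3\delta)t})$.

In the plane, $(-\Delta+4t^2)v(|z|)$ is twice the Dirac measure at the origin. Therefore
$$\int_{\mathbb C}y(|z|)\,v(|z-\ell|)=2\bigl((\eta-1)v\bigr)(\ell)=-\frac2\pi K_0(2t\ell).$$

Each unoriented saddle connection comes from two ordered pairs. By (13) and (17),
$$c_\gamma(b)=-\frac2\pi\,\#\{\mathfrak s\mid\gamma=\pm\gamma_{\mathfrak s}\}. \tag{19}$$
Theorem 1.3 follows from Theorem 1.2 and Lemma 6.1. ∎

### 6.5 Proof of Theorem 1.4

By Lemma 3.1, $\epsilon\ge|\gamma|^2|k_\gamma|$. It thus suffices to find $\gamma\in S_b$ with $|Z_\gamma|=M(b)$ and $c_\gamma(b)\ne0$. For $n=2$ this is given by (19). From now on let $n\ge3$.

#### 6.5.1 Spectral curves near a node

Fix $P_0\in X$. Consider the characteristic polynomials whose last coefficient vanishes to order at least two at $P_0$, and whose preceding coefficient vanishes at $P_0$. The bundle $K_X^n(-2P_0)$ is base point free. By Bertini's theorem, a general such polynomial $b_0$ defines a curve which is smooth away from the fibre over $P_0$.

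For general values of the leading coefficients at $P_0$, this fibre contains one node and $n-2$ smooth points. All $n$ branches through these points are unramified over $X$.

Let $b\in\mathcal A'$ be close to $b_0$, and let $\lambda_1,\lambda_2$ be the two eigenvalues near the node. By the normal form for deformations of a double zero [HM],
$$(\lambda_1-\lambda_2)^2=(z^2-z_0^2)\,dz^2$$
on a coordinate disc $Y$ of fixed radius around $P_0$. Here $z_0\ne0$, and $z_0\to0$ as $b\to b_0$. We take $Y$ so small that the other sheets are unramified over it, and $|\lambda_1-\lambda_2|\le|\lambda_i-\lambda_j|$ there for all $i\ne j$.

The segment $\mathfrak s=[-z_0,z_0]$ is a saddle connection whose length $\ell$ tends to zero. Its charge $\gamma$ lies in $S_b$ and generates $H_1(\pi^{-1}Y,\mathbb Z)$.

#### 6.5.2 Masses

Choose small fixed disjoint discs $Y_j$ about the other branch points of $\Sigma_{b_0}$. Their preimages in $\Sigma_b$ are unions of discs. We take $N$ inside the concentric half-size discs of $Y$ and the $Y_j$. Outside these half-size discs, all eigenvalue differences have a positive lower bound independent of $b$.

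Discard the parts of a web on which $c'=c''$, and split the web according to the connected components of its image in $X$. By the lower bound, there is $c_0>0$, independent of $b$ and $N$, such that a component of cost less than $c_0$ lies over $Y$, over some $Y_j$, or over a disc without branch points. In the last two cases its charge is zero.

Thus every class of mass less than $c_0$ is a multiple of $\gamma$. For $\ell<c_0$, this gives $M(b)=\ell$.

Let the discs of $N$ about $\pm z_0$ have radius $\delta$ in the metric $|\lambda_1-\lambda_2|$. The geodesics orthogonal to $\mathfrak s$, at distance greater than $\delta$ from both its endpoints, form a flat strip of width $\ell-2\delta$. This strip crosses $Y$ and avoids $N$.

A lift of each of these geodesics has intersection number $\pm1$ with $\gamma$. So a web over $Y$ of charge $\gamma$ must meet all of them. Hence $m_N(\gamma)\ge\ell-2\delta$.

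#### 6.5.3 The coefficient

Fix such a $b$, so close to $b_0$ that the balls of radius $\ell$ about $\pm z_0$ lie in $Y$. Over each ball, the rank two summand of $E$ has the local form used in §6.2. We define $\sigma_P$ as there on this summand, and as zero on the others.

Use the fiducial solution in these summands at $\pm z_0$. At the other branch points, use the construction of §4.1 on fixed discs. The error on those discs is $O(e^{-\varepsilon't})$, where $\varepsilon'>0$ does not depend on $\delta$. Choose $\delta$ with $5\delta<\varepsilon'$. This error then satisfies the bound required of $R_1$, and we include it in $R_1$.

By §6.5.2, (15) holds with $a=M=\ell$. The computations of §6.3 and §6.4 now apply, with $Y$ in place of $\tilde X$ and with $P,P'\in\{\pm z_0\}$.

On the lens, $\sigma_P$ and $\sigma_{P'}$ are parallel unitary involutions of the rank two summand which exchange its eigenlines. Hence
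$$\operatorname{tr}(\sigma_P\sigma_{P'})=\omega\chi(\gamma)+\bar\omega\chi(\gamma)^{-1}$$
for a constant $\omega$ with $|\omega|=1$. It follows that $|c_\gamma(b)|=2/\pi$.

This holds for every $b\in\mathcal A'$ sufficiently close to $b_0$. These points form a non-empty open set. ∎
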